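\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\hf}{\delta^{\mathrm{hf}}}
\newcommand{\hgt}{\operatorname{ht}}

\title{A linear bandwidth theorem for hypergraphs\\ under degree and local spectral conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
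\maketitle

\begin{abstract}
We extend the bandwidth theorem of B\"ottcher, Schacht and Taraz to $k$-uniform hypergraphs. If an $n$-vertex $k$-graph robustly has a Hamilton framework, then it contains every $n$-vertex $k$-partite $k$-graph of maximum degree $\Delta$ and bandwidth at most $2^{-\Delta^C}n$. The same holds for $t$-partite $k$-graphs and frameworks of $t$-cliques. In particular, minimum codegree $(1/2+o(1))n$ forces all spanning $k$-partite $k$-graphs of bounded degree and sublinear bandwidth. For $3$-graphs, so does minimum vertex degree $(5/9+o(1))\binom n2$, and so does spectral radius at least $(2/3+o(1))n$ in every vertex link. These constants are best possible. The theorem of Lang and Sanhueza-Matamala covered bandwidth $(\log\log n)^c$. Our bound also enlarges the clusters in their spanning blow-ups to $(\log n)^c$, which is optimal apart from the exponent. The proof combines dependent random choice, a potential function and absorption, and uses no regularity or blow-up lemma.
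\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $G$ be a $k$-uniform hypergraph, or $k$-graph, on $n$ vertices. We denote by $\delta_d(G)$ the least number of edges through a set of $d$ vertices, and by $\Delta_1(G)$ the largest number of edges through a vertex. When $k=3$, the link of a vertex is the graph of pairs that complete it to an edge, and $\sigma(G)$ is the least adjacency spectral radius of a link. A closed tight walk of order $m$ is a cyclic sequence of $m$ vertices in which any $k$ consecutive terms form an edge. If it lists every vertex once, it is a tight Hamilton cycle. The \emph{shadow} of a $k$-graph $H$ is the graph joining two vertices whenever they lie in a common edge. Neighbourhoods, distances and components of $H$ always refer to the shadow. We call $H$ \emph{$t$-partite} if its shadow is $t$-colourable. Its \emph{bandwidth} is the least $b$ for which the vertices can be ordered so that neighbours are at most $b$ places apart.

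The asymptotic minimum $d$-degree that forces a tight Hamilton cycle is $\frac12\binom{n-d}{k-d}$ for $d=k-1$, by R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. The constant is $5/9$ for $d=k-2$~\cite{RRRSS,PRRS,LSdegree} and $5/8$ for $d=k-3$~\cite{LSV}. The lower bounds come from constructions of Han and Zhao~\cite{HanZhao}; see~\cite{LWZZ} for recent progress on larger $k-d$. For $3$-graphs, Liu~\cite{Liu} determined the exact threshold $2n/3+O(1)$ for $\sigma(G)$, and showed that neither the spectral condition nor the vertex degree condition implies the other.

For graphs, Hamilton cycles are one instance of a much more general statement. The bandwidth theorem of B\"ottcher, Schacht and Taraz~\cite{BST}, conjectured by Bollob\'as and Koml\'os, says that minimum degree $(1-1/t+o(1))n$ forces \emph{every} spanning $t$-colourable graph of bounded degree and bandwidth $o(n)$. For hypergraphs, results of this kind were obtained for particular families, such as $k$-partite tilings~\cite{Mycroft}, bounded-degree hypertrees~\cite{PSStrees} and powers of cycles~\cite{PSSpowers}. The closest earlier result is due to Lang and Sanhueza-Matamala~\cite{LSband}. They isolated local conditions, called Hamilton frameworks, that force all spanning blow-ups of powers of tight cycles with clusters of size at most $(\log\log n)^c$. This covers bandwidth $(\log\log n)^c$, and it is the route to Hamilton cycles in the nonextremal part of~\cite{Liu}. They point out that the method used for graphs lacks a hypergraph counterpart, since the blow-up lemma of Keevash~\cite{Keevash} is not available with suitable image restrictions.

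Here we show that Hamilton frameworks force all such hypergraphs of bounded degree up to linear bandwidth. To our knowledge, this is the first theorem of this kind for $k\ge3$. The degree may also grow like a power of $\log n$.

Call an $n$-vertex $k$-graph $H$ \emph{$(t,\beta)$-thin} if at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $H$ is $t$-partite, and one can delete at most $\beta n$ vertices so that every remaining component has at most $\beta n$ vertices.
\item $V(H)$ has a partition into cyclically ordered clusters of size at most $\beta n$ such that each edge has its vertices in distinct clusters, chosen from $t$ consecutive ones.
\end{enumerate}
Either alternative implies $\beta n\ge1$. Alternative~(b) describes the subgraphs of blow-ups of the $(t-k+1)$st power of a tight cycle. A $t$-partite $k$-graph of bandwidth $b$ with $1\le b\le\beta^2n/2$ satisfies~(a): delete $b$ consecutive vertices after every $\lfloor\beta n\rfloor$ vertices of the ordering.

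Let $2\le k\le t\le s$, and let $K_t(G)$ be the $t$-graph of $t$-vertex cliques of $G$. A $t$-graph is \emph{tightly connected} if any two edges are joined by a sequence of edges in which consecutive members share $t-1$ vertices. A \emph{$(t,s)$-framework} in $G$ consists of a family $\mathcal S$ of $s$-subsets of $V(G)$ and subgraphs $F(S)\subseteq K_t(G[S])$, for $S\in\mathcal S$, with the following properties.
\begin{enumerate}[label=(F\arabic*)]
\item $F(S)$ is tightly connected.
\item $F(S)$ has nonnegative edge weights summing to one at each vertex of $S$.
\item $F(S)$ contains a closed tight walk of order $1$ modulo $t$.
\item $F(S)\cup F(S')$ is tightly connected whenever $S,S'\in\mathcal S$ and $|S\cap S'|=s-1$.
\item Every vertex lies in at least $(1-s^{-2})\binom{n-1}{s-1}$ members of $\mathcal S$.
\end{enumerate}
These are the conditions of~\cite[Definitions~3.1 and~3.4]{LSband}, except that (F5) is required for single vertices and not for larger sets.

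\begin{theorem}\label{thm:main}
For every $s\ge200$ there is $C$ such that the following holds for all $2\le k\le t\le s$ and $\Delta\ge2$. An $n$-vertex $k$-graph with a $(t,s)$-framework contains every $(t,2^{-\Delta^C})$-thin $k$-graph $H$ with $n$ vertices and $\Delta_1(H)\le\Delta$.
\end{theorem}

The framework threshold $\hf_d(k,t)$ of~\cite{LSband} is the infimum of all $\delta$ with the following property. For every $\varepsilon>0$ and all large $s$, one can assign to each $s$-vertex $k$-graph $G'$ with $\delta_d(G')\ge(\delta+\varepsilon)\binom{s-d}{k-d}$ a subgraph of $K_t(G')$ satisfying (F1)--(F3), so that (F4) holds whenever two such $k$-graphs arise from a common $(s+1)$-vertex $k$-graph by deleting different vertices. It is shown in~\cite{LSband} that
\begin{equation}\label{eq:values}
\hf_{k-1}(k,k)=\tfrac12,\qquad \hf_{k-2}(k,k)=\tfrac59,\qquad \hf_{k-3}(k,k)=\tfrac58,
\end{equation}
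and that
\[
\hf_d(k,k)\le1-\frac1{2(k-d)},\qquad
\hf_{k-1}(k,t)\le1-\left(\binom{t-1}{k-1}+\binom{t-2}{k-2}\right)^{-1}.
\]

\begin{theorem}\label{thm:degree}
For $1\le d<k\le t$ and $\varepsilon>0$ there is $C$ such that the following holds for all $\Delta\ge2$. An $n$-vertex $k$-graph $G$ with $\delta_d(G)\ge(\hf_d(k,t)+\varepsilon)\binom{n-d}{k-d}$ contains every $(t,2^{-\Delta^C})$-thin $k$-graph $H$ with $n$ vertices and $\Delta_1(H)\le\Delta$.
\end{theorem}

\begin{theorem}\label{thm:spectral}
For every $\varepsilon>0$ there is $C$ such that the following holds for all $\Delta\ge2$. An $n$-vertex $3$-graph $G$ with $\sigma(G)\ge(2/3+\varepsilon)n$ contains every $(3,2^{-\Delta^C})$-thin $3$-graph $H$ with $n$ vertices and $\Delta_1(H)\le\Delta$.
\end{theorem}

For $k=2$, Theorem~\ref{thm:degree} recovers the bandwidth theorem stated above, with an explicit dependence on $\Delta$. That dependence has further consequences.

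\begin{corollary}\label{cor:polylog}
In each of Theorems~\ref{thm:main}--\ref{thm:spectral} there is $c>0$ such that, for large $n$, the host contains the following. Here $k=t=3$ in the case of Theorem~\ref{thm:spectral}.
\begin{enumerate}
\item Every $n$-vertex blow-up of the $(t-k+1)$st power of a tight cycle with clusters of size at most $(\log n)^c$.
\item If $k=3$, every $t$-colourable triangulation of the sphere with $n$ vertices and maximum degree at most $(\log n)^c$.
\end{enumerate}
\end{corollary}

Thus codegree $(1/2+\varepsilon)n$ forces every prescribed spanning $3$-colourable triangulation of such degree. By the four colour theorem, codegree $(4/5+\varepsilon)n$ forces every spanning triangulation of the sphere of such degree. For the different problem of finding some spanning triangulation, see~\cite{GHMN}.

\begin{proposition}\label{prop:sharp}
The constant $2/3$ in Theorem~\ref{thm:spectral} and the constants~\eqref{eq:values} in Theorem~\ref{thm:degree} cannot be decreased. The factor $2^{-\Delta^C}$ cannot be replaced by $2^{-o(\Delta)}$, and the first part of Corollary~\ref{cor:polylog} fails for $c>1/(k-1)$.
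\end{proposition}
\begin{proof}
A tight Hamilton cycle is $(k,1/n)$-thin and has maximum degree $k$. The first assertion therefore follows from the constructions in~\cite[Proposition~1.3]{Liu} and~\cite{HanZhao}.

For the others, fix a small $\zeta>0$ and let $b$ be the least integer with $b^{k-1}\ge(4k/\zeta)\ln n$. Keep each $k$-set independently with probability $1-\zeta/2$. With high probability all codegrees are at least $(1-\zeta)n$. The expected number of complete $k$-partite $k$-graphs with parts of size $b$ is at most $n^{kb}e^{-\zeta b^k/2}=o(1)$. So some host contains no such subgraph. Adding isolated vertices to this subgraph gives a $(k,kb/n)$-thin $k$-graph of maximum degree $b^{k-1}=O(\log n)$, and both assertions follow.
\end{proof}

The proof starts from a homomorphism of $H$ onto a bounded set of host vertices, which we call witnesses. The vertices of $H$ are then moved, one class at a time, to distinct final positions. This step is a form of the dependent random choice argument of Conlon, Fox and Sudakov~\cite{CFS}; Lee~\cite{Lee} used dependent random choice for bandwidth problems in graphs. We cut $H$ into small pieces and keep the separator at one fixed set of witnesses until the end. Each piece can then choose its own witnesses according to the vertices still available. A potential function keeps the set of available vertices rich in framework edges. Its analysis uses the connection between fractional matchings and small deviation inequalities from~\cite{AFHRRS,FerberJain}. The last vertices are inserted by switching, in the spirit of~\cite{BMPP}, with the help of the robust bipartite graphs of Montgomery~\cite{Montgomery}.

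Section~\ref{sec:tools} develops the embedding tool, and Section~\ref{sec:routes} derives homomorphisms from a framework. Section~\ref{sec:spanning} proves Theorem~\ref{thm:main}, and Section~\ref{sec:applications} deduces the other results. A homomorphism is a vertex map sending edges to edges. In Sections~\ref{sec:tools}--\ref{sec:spanning} we fix $2\le k\le t\le s$ with $s\ge200$ and an $n$-vertex $k$-graph $G$ on a set $V$. Implicit constants depend only on $s$, and $n$ is large in terms of $s$. We use the same symbol for a tuple and for its set of entries.

\section{Witnesses and safe extensions}\label{sec:tools}

Let $D\ge2$, and let $J$ be a $k$-graph whose shadow has maximum degree at most $D$. For $a\in V(J)$ and a map $f$ from $N(a)$ to $V$, put
\[
\Gamma_a(f)=\{u\in V: f(e\setminus\{a\})\cup\{u\}\in E(G)\text{ for every edge $e$ of $J$ containing }a\}.
\]
If $\psi:J\to G$ is a homomorphism, then $\Gamma_a(\psi)$ is the set of positions to which $a$ can be moved.

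Put $\Pi=2^{D^{k-1}}(4s)^D$. Given $0<\eta\le1/2$, define $\gamma_0=\eta$ and
\begin{equation}\label{eq:scales}
\theta_j=\frac{\gamma_{j-1}}{12sD},\qquad \gamma_j=\frac{\eta\,\theta_j^{D+1}}{4s\Pi}\quad(1\le j\le2s),\qquad \eta^*=\gamma_{2s}.
\end{equation}
Both sequences decrease, and $\eta\ge\eta^*\ge\eta^{D^{O(1)}}$.

Let $\ell\le2s$, let $A_1,\ldots,A_\ell,\Lambda\subseteq V$ with $|\Lambda|\le s$, and let $\bw\in A_1\times\cdots\times A_\ell$. A map $f:N(a)\to V$ is \emph{$j$-poor} if some of its values, possibly none, can be replaced by vertices of $\Lambda\cup\{w_{j+1},\ldots,w_\ell\}$ so that the resulting map $f'$ satisfies
\begin{equation}\label{eq:poor}
w_j\in\Gamma_a(f')\qquad\text{and}\qquad|\Gamma_a(f')\cap A_j|<\gamma_jn.
\end{equation}
We call $\bw$ an \emph{$\eta$-frame over $\Lambda$}, for the sets $A_j$, if for all $J$, $a$ and $j$ the proportion of $j$-poor maps is at most $\theta_j^{D+1}$. In particular, a frame can be chosen before $J$ is known.

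\begin{lemma}\label{lem:frame}
Every family $\mathcal K\subseteq A_1\times\cdots\times A_\ell$ with $|\mathcal K|\ge\eta n^\ell$ contains an $\eta$-frame over $\Lambda$.
\end{lemma}
\begin{proof}
The proportion of $j$-poor maps depends on $J$ and $a$ only through the $(k-1)$-graph $\{e\setminus\{a\}:a\in e\}$. Adding isolated vertices does not change this proportion. It therefore suffices to consider the at most $2^{D^{k-1}}$ such $(k-1)$-graphs on a fixed $D$-set. Fix one of them and an index $j$.

A replacement rule specifies, for each of the $D$ vertices, whether its value is kept, replaced by a given element of $\Lambda$, or replaced by $w_i$ for a given $i>j$. There are at most $(4s)^D$ rules. The rule, the map $f$ and the entries $w_i$ with $i\ne j$ determine $f'$. Fewer than $\gamma_jn$ choices of $w_j\in A_j$ then satisfy~\eqref{eq:poor}. Hence the proportion of $j$-poor maps, averaged over $\bw\in\mathcal K$, is at most $(4s)^D\gamma_j/\eta$. By Markov's inequality, it exceeds $\theta_j^{D+1}$ for at most a proportion $(4s)^D/(4s\Pi)$ of $\mathcal K$. Summing over $j$ and the $(k-1)$-graphs excludes at most half of $\mathcal K$.
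\end{proof}

A \emph{partial embedding} of $J$ is a homomorphism $\psi:J\to G$ together with a set of \emph{settled} vertices on which $\psi$ is injective. Every other vertex \emph{waits} at its image. A host vertex is \emph{used} if it is the image of a settled vertex. Settled vertices are never moved.

A \emph{test} of a frame is a pair $(a,j)$ with $a\in V(J)$ and $j\le\ell$. Its \emph{tolerance} is $\theta_j$. Its \emph{risk} is the proportion of $j$-poor maps among the maps $N(a)\to V$ that agree with $\psi$ on all settled vertices. The test is \emph{safe} if its risk is at most $\theta_j^{1+u}$, where $u$ is the number of waiting neighbours of $a$. A test is safe if no neighbour of $a$ is settled, and moving waiting vertices has no effect on safety.

\begin{lemma}\label{lem:safe}
If some waiting vertices are settled at independent uniformly random positions in $V$, then a safe test becomes unsafe with probability at most its tolerance.
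\end{lemma}
\begin{proof}
Suppose that $i\ge1$ of these vertices lie in $N(a)$; otherwise nothing changes. The expected new risk equals the old risk, which is at most $\theta_j^{1+u}$. So the new risk exceeds $\theta_j^{1+u-i}$ with probability at most $\theta_j^i\le\theta_j$.
\end{proof}

\begin{lemma}\label{lem:settle}
Let $\bw$ be an $\eta$-frame over $\Lambda$ whose entries are distinct and lie outside $\Lambda$. Consider a partial embedding in which every waiting vertex waits in $\bw\cup\Lambda$, and let $X$ be the set of vertices waiting in $\bw$. Suppose that:
\begin{enumerate}
\item the tests $(a,j)$ of $\bw$ with $a\in X$ are safe;
\item $|X|$ plus the number of used vertices in $A_1\cup\cdots\cup A_\ell$ is at most $\eta^*n/2$.
\end{enumerate}
Let $\mathcal T$ be a family of safe tests of other frames, at most $s$ for each vertex of $J$, with tolerances at most $\eta^*/(12sD)$. Then $X$ can be settled, with the vertices waiting at $w_j$ placed in $A_j$, so that no other vertex moves and the tests in $\mathcal T$ remain safe.
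\end{lemma}
\begin{proof}
For $j=1,\ldots,\ell$ in turn, settle the vertices waiting at $w_j$ one at a time. During stage $j$, keep safe all tests in $\mathcal T$ and all tests $(a',i)$ such that $i>j$ and $a'$ waits at $w_i$.

Let $a$ wait at $w_j$. Vertices with the same image under a homomorphism are not adjacent. Thus no neighbour of $a$ is treated in stage $j$, the test $(a,j)$ is still safe, and every waiting neighbour of $a$ waits in $\Lambda\cup\{w_{j+1},\ldots,w_\ell\}$. Also $w_j\in\Gamma_a(\psi)$. If $|\Gamma_a(\psi)\cap A_j|<\gamma_jn$, then every map on $N(a)$ that agrees with $\psi$ on the settled neighbours would be $j$-poor. The risk would be one, a contradiction.

Hence $a$ has at least $\gamma_jn$ possible positions in $A_j$. At most $\eta^*n/2\le\gamma_jn/2$ of them are used. Settling $a$ affects at most $(s+1)D$ of the tests that we keep safe, and each of these has tolerance at most $\gamma_j/(12sD)$. By Lemma~\ref{lem:safe}, they exclude at most $\gamma_jn/4$ further positions. A position therefore remains.
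\end{proof}

\section{Homomorphisms from a framework}\label{sec:routes}

\subsection{States and routes}
We use $\mathbb Z_t$ as the set of colours and put $r=(3s)^t$. A \emph{state} of a $t$-graph $K$ is a bijection from $\mathbb Z_t$ onto an edge of $K$. Two states are \emph{adjacent} if they differ in at most one colour. A \emph{route} is a sequence $\tau_0,\ldots,\tau_r$ of states in which consecutive members are adjacent; repetitions are allowed.

\begin{lemma}\label{lem:states}
Let $K$ be a tightly connected $t$-graph on at most $3s$ vertices with a closed tight walk of order $1$ modulo $t$. For every state $\pi$ and every edge $e$ of $K$, there are states $\pi^1,\ldots,\pi^t$ with image $e$, each the end of a route starting at $\pi$, such that $\{\pi^1(c),\ldots,\pi^t(c)\}=e$ for every colour $c$.
\end{lemma}
\begin{proof}
There are at most $r$ states, so it suffices to find the $\pi^i$ in the component of $\pi$ under adjacency. By tight connectivity, each component contains a state on every edge. Composing with a permutation of the colours maps components to components.

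Let $v_1,\ldots,v_L$ be the closed walk, extended periodically. Let $\tau_i$ be the state that gives colour $j\bmod t$ to $v_j$ for $i<j\le i+t$. Consecutive states $\tau_i,\tau_{i+1}$ are adjacent, and $\tau_L(c)=\tau_0(c-1)$ because $L\equiv1\pmod t$. Thus the component $\mathcal C$ of $\tau_0$ is invariant under rotation of the colours. The $t$ rotations of a state of $\mathcal C$ on $e$ take every value of $e$ in every colour. Finally, $\mathcal C$ contains a state with the same image as $\pi$. So the component of $\pi$ is obtained from $\mathcal C$ by permuting the colours, and this preserves the required property.
\end{proof}

\begin{lemma}\label{lem:height}
Let $\tau_0,\ldots,\tau_r$ be a route, and let $e$ be a set with maps $\chi:e\to\mathbb Z_t$ and $\hgt:e\to\{0,\ldots,r\}$. Suppose that $\chi$ is injective and that any two values of $\hgt$ differ by at most one. Then $a\mapsto\tau_{\hgt(a)}(\chi(a))$ maps $e$ injectively into the image of one state of the route.
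\end{lemma}
\begin{proof}
The heights lie in $\{i,i+1\}$ for some $i<r$, and $\tau_i,\tau_{i+1}$ agree outside some colour $c$. If $e$ has an element of colour $c$, let $i'$ be its height; otherwise let $i'=i$. The map equals $\tau_{i'}\circ\chi$.
\end{proof}

\subsection{Central tuples}
From now on, fix a $(t,s)$-framework in $G$. For $\bx,\by\in V^s$, write $\bx\to\by$ if their $2s$ entries are distinct and all the sets
\[
\{y_1,\ldots,y_i,x_{i+1},\ldots,x_s\},\qquad0\le i\le s,
\]
belong to $\mathcal S$. In that case let $F(\bx,\by)$ be the union of $F(S)$ over these $s+1$ sets. By (F4), it is tightly connected. It contains $F(\bx)$ and $F(\by)$. Call $\bz\in V^s$ \emph{central} if $\by\to\bz$ for at least $(1-3/s)n^s$ tuples $\by$.

\begin{lemma}\label{lem:central}
At least half of the tuples in $V^s$ are central. Moreover, the following hold for every central $\bz$ and every $v\in V$.
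\begin{enumerate}
\item The relations $\bx\to\by\to\bz$ hold for all but a proportion $4.1/s$ of the pairs $(\bx,\by)$ with $x_s=v$.
\item For at least half of all $\by\in V^s$, we have $\by\to\bz$, and there are a tightly connected $K\subseteq K_t(G[\by\cup\bz])$ containing $F(\bz)$, an edge $e\subseteq\by$ of $K$ and a vertex $u\in e$ such that $(e\setminus\{u\})\cup\{v\}\in K_t(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\bx,\by$ uniformly subject to $x_s=v$. By (F5) and a union bound, $\bx\to\by$ fails with probability at most $(s+1)/s^2+O(1/n)\le1.1/s$. This gives the first numbered assertion. Averaging over $v$ and applying Markov's inequality shows that the proportion of noncentral tuples is at most $1.1/3<1/2$.

For at least half of all $\by$, we have $\by\to\bz$, $v\notin\by$ and $S=\{y_1,\ldots,y_{s-1},v\}\in\mathcal S$. By (F2), some edge of $F(S)$ contains $v$. By (F4), it is joined to an edge of $F(\by)$ by a sequence of edges of $F(S)\cup F(\by)$ in which consecutive members share $t-1$ vertices. Consider the part of this sequence after the last edge containing $v$. All its edges lie in $\by$. Take $e$ to be the first of them, and obtain $K$ by adding them to $F(\by,\bz)$.
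\end{proof}

\subsection{Separating the guest}
\begin{lemma}\label{lem:separate}
Let $H$ be a $(t,\beta)$-thin $k$-graph on $n$ vertices, where $\beta$ is small in terms of $s$ and $2\beta\le\lambda\le1$, and let $\bz\in\mathcal S$. There are a set $T\subseteq V(H)$, a partition of $V(H)\setminus T$ into \emph{pieces}, a homomorphism $\psi_0:H\to G[\bz]$, a state $\pi$ of $F(\bz)$ and a map $\chi:V(H)\setminus T\to\mathbb Z_t$ such that:
\begin{enumerate}
\item $|T|=O(\beta n/\lambda)$, each piece has at most $\lambda n$ vertices, and no edge meets two pieces;
\item $\psi_0(a)=\pi(\chi(a))$ for every $a\notin T$.
\end{enumerate}
In particular, neighbours outside $T$ have different colours under $\chi$.
\end{lemma}
\begin{proof}
In case~(a), let $T$ be the deleted set and let the pieces be the remaining components. Define $\psi_0$ by composing a proper $t$-colouring with any state of $F(\bz)$.

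In case~(b), let $M\ge1/\beta$ be the number of clusters. Let $v_1,\ldots,v_L$ be a shortest closed tight walk in $F(\bz)$ with $L\equiv1\pmod t$. There are finitely many $t$-graphs on $s$ vertices, so $L=O(1)$. Choose $0\le j<t$ with $j\equiv M\pmod t$. Then $j$ copies of $v_1,\ldots,v_L$, followed by $(M-jL)/t\ge1$ copies of $v_1,\ldots,v_t$, form a closed tight walk of order $M$. Mapping the clusters to its terms defines $\psi_0$. Put $\pi(c)=v_c$ for $1\le c\le t$.

Place the first $jL+t$ clusters in $T$. Then repeatedly take consecutive clusters until their total size reaches $\lambda n/2$, make them a piece, and place the next $t$ clusters in $T$. Stop when the clusters run out. Every piece has at most $\lambda n/2+\beta n\le\lambda n$ vertices, and $T$ consists of $O(1/\lambda)$ clusters. Outside $T$, the map $\psi_0$ takes values in the image of $\pi$, and this defines $\chi$.
\end{proof}

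Let $Q$ be a union of pieces, still placed by $\psi_0$, and let $\tau_0=\pi,\tau_1,\ldots,\tau_r$ be a route in $K_t(G)$. To \emph{send $Q$ along this route} is to move each $a\in Q$ to $\tau_{\hgt(a)}(\chi(a))$, where
\[
\hgt(a)=\min\{\operatorname{dist}_H(a,T)-1,\,r\}.
\]
The result is again a homomorphism. Indeed, edges meeting $T$ do not move, and Lemma~\ref{lem:height} applies to the edges inside $Q$.

\section{Spanning embeddings}\label{sec:spanning}

We use two known results. The first is due to Montgomery~\cite[Lemma~10.7]{Montgomery}, and the second to Feige~\cite[Theorem~1]{Feige}.

\begin{lemma}[Montgomery]\label{lem:montgomery}
For all sufficiently large $h$, there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\mathbin{\dot\cup}Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, in which $X$ has a perfect matching to $Y\cup Z'$ for every $h$-subset $Z'$ of $Z$.
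\end{lemma}

\begin{lemma}[Feige]\label{lem:feige}
If $X_1,\ldots,X_\ell$ are independent nonnegative random variables of mean one, then $\Pr(X_1+\cdots+X_\ell<\ell+1)\ge1/13$.
\end{lemma}

\subsection{Parameters and the auxiliary hypergraph}
Let $G$ and $H$ be as in Theorem~\ref{thm:main}, and put $D=102k\Delta$. In this section, $x\ll y$ means that $x=y^{D^{C'}}$ for a sufficiently large constant $C'$ depending only on $s$. Choose, from right to left,
\begin{equation}\label{eq:hierarchy}
\beta\ll\eta_0\ll\lambda\ll\eta_2\ll\xi\ll\mu\ll\alpha\ll\eta_1\ll\kappa\ll1/2.
\end{equation}
Since $\Delta\ge2$, we have $\beta\ge2^{-\Delta^C}$ for a suitable $C=C(s)$. We may thus assume that $H$ is $(t,\beta)$-thin, and hence that $n\ge1/\beta$. By~\eqref{eq:scales}, we may also assume that $\alpha\le\eta_1^*/2$ and $\lambda\le\eta_2^*/2$. In particular, $\eta_0\le\min\{\eta_1^*,\eta_2^*\}$.

Put $m=\lceil\mu n\rceil$. By Lemma~\ref{lem:central} and averaging, there is a set $R\subseteq V$ of size $\lfloor m/4\rfloor$ such that $R^s$ contains at least $|R|^s/4\ge\eta_0n^s$ central tuples. Lemma~\ref{lem:frame} gives a central tuple $\bz\in R^s$ that is an $\eta_0$-frame over $\varnothing$, with all sets $A_j$ equal to $R$. Its tests have tolerance at most $\eta_0/(12sD)$. They can therefore serve as the family $\mathcal T$ in Lemma~\ref{lem:settle} for any $\eta_1$-frame or $\eta_2$-frame.

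Apply Lemma~\ref{lem:separate} with this $\bz$. Call a vertex of $H$ \emph{near} if its distance from $T$ is at most $2r+3$. The number of near vertices is at most
\begin{equation}\label{eq:near}
D^{2r+4}|T|\le\eta_0^*n/2\le\lambda n.
\end{equation}
Let $Q_0$ be a union of pieces with $\alpha n/2\le|Q_0|\le\alpha n$. For some colour $c$, it has at least $\alpha n/(4t)$ vertices of colour $c$ that are not near. Put
\[
h=\left\lfloor\frac{\alpha n}{4t(r+4)D^{2r+4}}\right\rfloor,
\]
so that $\kappa h\ge2m$. Greedily choose $(r+4)h$ of these vertices at pairwise distance at least $2r+4$, and call them \emph{centres}. Divide the centres into $h$ \emph{chains} $a_0,\ldots,a_r$ and $3h$ \emph{tokens}.

We replace the centres by new vertices, each \emph{attached} to some centres.
\begin{enumerate}
\item For each chain, create $b_0,\ldots,b_r$. Attach $b_i$ to $a_i$, and also to $a_{i-1}$ if $i\ge1$.
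\item In the graph of Lemma~\ref{lem:montgomery}, identify $X$ with the tokens, and identify $h$ vertices of $Z$ with the vertices $b_0$ of the chains. Delete $m$ other vertices of $Z$. The remaining $h-m$ vertices of $Z$ and the $2h$ vertices of $Y$ are new vertices, called \emph{helpers}. Attach each helper and each $b_0$ to its neighbours in $X$.
\end{enumerate}
Obtain $J$ from $H$ by deleting the centres and adding the new vertices, with an edge $(e\setminus\{a\})\cup\{b\}$ whenever $b$ is attached to $a$ and $a\in e\in E(H)$. Each edge of $H$ contains at most one centre. The shadow of $J$ has maximum degree at most $D$, and
\begin{equation}\label{eq:order}
|V(J)|=n-m.
\end{equation}
Let $Q_0^+$ consist of the new vertices and the vertices of $Q_0$ that are not centres. Give all new vertices colour $c$ and place them at $\pi(c)$. Together with $\psi_0$, this defines a partial embedding $\psi$ of $J$ in which no vertex is settled.

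We will process $Q_0^+$ and then the remaining pieces, one at a time. Between these steps we maintain the following condition.
\begin{enumerate}[label=(I)]
\item All tests of $\bz$ are safe, and no vertex of $R$ is used. Every waiting vertex waits in $\bz$. The vertices in $T$ and in the unprocessed pieces wait at their initial positions, and all other waiting vertices are near.
\end{enumerate}

\subsection{Absorption}
A chain \emph{accepts} $v\in V$ if all neighbours of its last centre $a_r$ are settled and $\psi(e\setminus\{a_r\})\cup\{v\}\in E(G)$ for every edge $e$ of $H$ containing $a_r$.

\begin{claim}\label{clm:absorber}
We can process $Q_0^+$ so that \textup{(I)} holds and every vertex of $V$ is accepted by at least $m$ chains.
\end{claim}
\begin{proof}
At least $n^s/4$ tuples $\bw\in(V\setminus R)^s$ are central and satisfy $\bw\to\bz$. By Lemma~\ref{lem:frame}, one of them is an $\eta_1$-frame over $\bz$, with all $A_j=V\setminus R$. Lemma~\ref{lem:states}, applied to $F(\bw,\bz)$, gives a route from $\pi$ to a state $\tau$ of $F(\bw)$. Send $Q_0$ along it, and place all new vertices at $\tau(c)$. Every vertex $a$ with $1\le\operatorname{dist}_H(a,a')\le r+1$ for a centre $a'$ now waits at $\tau(\chi(a))$. In particular, $\psi$ is still a homomorphism of $J$. Nothing is settled, so all tests are safe.

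We treat the chains in turn. For a chain, let $B$ consist of $b_0,\ldots,b_r$ and the vertices at distance between $1$ and $r$ in $H$ from one of its centres. Then $|B|\le D^{O(1)}$. The sets $B$ of different chains are disjoint and not adjacent in $J$. So the treatment of earlier chains does not move any vertex in $B$ or adjacent to $B$.

An \emph{option} is a pair of maps $\varphi:B\to\{0,\ldots,s\}$ and $f:B\to V$. It settles $a\in B$ at $f(a)$ if $\varphi(a)=0$, and lets $a$ wait at $w_{\varphi(a)}$ otherwise. It is \emph{legal} if the result is a partial embedding that uses no vertex of $R$ and in which all tests of $\bz$ and $\bw$ are safe. We show that, for each $v\in V$,
\begin{equation}\label{eq:option}
\Pr(\text{a uniformly random option is legal and makes the chain accept }v)\ge\kappa.
\end{equation}

Apply Lemma~\ref{lem:central}(2) to $\bw$ and $v$, and then Lemma~\ref{lem:states}. For at least half of all $\by$, we obtain a route $\tau_0=\tau,\tau_1,\ldots,\tau_r$ in $K_t(G[\by\cup\bw])$ such that the image of $\tau_r$ lies in $\by$ and remains a clique when $\tau_r(c)$ is replaced by $v$. Written in the symbols $y_1,\ldots,y_s,w_1,\ldots,w_s$, there are only $O(1)$ possible routes. Fix one that occurs for a set $\mathcal Y$ of $\Omega(n^s)$ tuples $\by$.

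Assign the symbol $\tau_i(c)$ to $b_i$. To a vertex $a$ at distance $d\in\{1,\ldots,r\}$ from $a_i$, assign the symbol $\tau_{\max\{i+1-d,0\}}(\chi(a))$. Vertices adjacent to $B$ but outside it keep their symbols $\tau_0(\chi(a))$. Every edge of $J$ meeting $B$ is then mapped injectively into one state of the route, as we now check.
\begin{itemize}
\item For an edge of $H$, this is Lemma~\ref{lem:height}.
\item The neighbours of $a_i$ are assigned according to $\tau_i$. So an edge at $a_i$ copied to $b_i$ maps into $\tau_i$.
\item Its copy at $b_{i+1}$ maps into $\tau_{i+1}$ if $\tau_i(c)\ne\tau_{i+1}(c)$, and into $\tau_i$ otherwise.
\item An edge at a token copied to $b_0$ maps into $\tau_0$.
\end{itemize}

With probability $(s+1)^{-|B|}$, the map $\varphi$ is $0$ on the vertices with a symbol $y_j$ and is $j$ on those with symbol $w_j$. For each $j$, list the $f$-values of the vertices with symbol $y_j$, and add independent uniform vertices until the list has length $|B|$. By $s$ applications of Jensen's inequality, all transversals of these $s$ lists lie in $\mathcal Y$ with probability at least $(|\mathcal Y|/n^s)^{|B|^s}$. If both events occur, the option gives a homomorphism. It also makes the chain accept $v$, because the neighbours of $a_r$ have symbols $\tau_r(c')$ with $c'\ne c$, and these are among $y_1,\ldots,y_s$. By~\eqref{eq:hierarchy}, both events occur with probability at least $2\kappa$.

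The probability that $f$ repeats a value, or takes a value that is used or lies in $R$, is at most $|B|^2/n+(\alpha+\mu)|B|$. At most $2sD|B|$ tests are affected by the option, and their tolerances are at most $\eta_1$. By Lemma~\ref{lem:safe}, applied after conditioning on $\varphi$, some test becomes unsafe with probability at most $2sD|B|\eta_1$. These two bounds sum to at most $\kappa$, which proves~\eqref{eq:option}.

For each chain, choose a uniformly random legal option. By~\eqref{eq:option}, the number of chains accepting a fixed $v$ stochastically dominates a binomial variable with parameters $h$ and $\kappa$. It is less than $m\le\kappa h/2$ with probability at most $e^{-\kappa h/8}\le e^{-m/4}<1/n$, since $m\ge\sqrt n$. Fix options for which every $v$ is accepted by at least $m$ chains.

Finally, $|Q_0^+|\le\alpha n\le\eta_1^*n/2$. Lemma~\ref{lem:settle} therefore settles all vertices waiting in $\bw$ and keeps the tests of $\bz$ safe. The vertices of $Q_0^+$ that still wait are in $\bz$, and hence are near.
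\end{proof}

\subsection{The almost spanning embedding}
For $W\subseteq V\setminus R$ and $v\in W$, let $\nu_W(v)$ be the proportion of pairs $(\bx,\by)\in W^s\times W^s$ with $x_s=v$ for which $\bx\to\by\to\bz$ fails. Put $\nu=5/s$. The next claim embeds one piece so that its image has almost average weight under any prescribed weighting.

\begin{claim}\label{clm:piece}
Suppose that \textup{(I)} holds. Let $W\subseteq V\setminus R$ be a set of at least $\mu n/2$ unused vertices with $\nu_W(v)\le2\nu$ for all $v\in W$. Let $g:W\to[0,1]$ have mean $\bar g$. Then any unprocessed piece $Q$ can be processed so that \textup{(I)} persists and the set $Z$ of newly used vertices lies in $W$ and satisfies
\[
\sum_{u\in Z}\bigl(\bar g-g(u)\bigr)\le2\xi|Z|+n_Q,
\]
where $n_Q$ is the number of near vertices in $Q$.
\end{claim}
\begin{proof}
Let $g^*$ be the $\lceil\xi|W|\rceil$-th largest value of $g$, counted with multiplicity. Let $\omega$ be the mean of $\max\{g^*-g,0\}$ on $W$. Fewer than $\xi|W|$ values exceed $g^*$, so $g^*-\omega\ge\bar g-\xi$.

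Fix $x_s\in W$ with $g(x_s)\ge g^*$, and choose the other entries of $\bx$ and $\by$ independently and uniformly from $W$. With probability at least $1/13$, we have $\sum_{i<s}\max\{g^*-g(x_i),0\}\le s\omega$. This is Lemma~\ref{lem:feige} if $\omega>0$, and is trivial otherwise. In that event,
\begin{equation}\label{eq:heavy}
g(x_1)+\cdots+g(x_s)\ge s(g^*-\omega)\ge s(\bar g-\xi).
\end{equation}
The relations $\bx\to\by\to\bz$ fail with probability at most $2\nu\le1/20$. Since $1/13-1/20>1/40$, at least $\xi|W|^{2s}/40$ pairs $(\bx,\by)$ satisfy these relations and~\eqref{eq:heavy}.

By the pigeonhole principle, at least $\eta_2n^{2s}$ of these pairs have the same values $g_i=\xi\lfloor g(x_i)/\xi\rfloor$ for $1\le i\le s$. Put $A_i=\{u\in W:g(u)\ge g_i\}$ for $i\le s$, and $A_i=W$ for $s<i\le2s$. By Lemma~\ref{lem:frame}, one of these pairs $(\bx,\by)$ is an $\eta_2$-frame over $\bz$ for the sets $A_i$. Write $\hat g(x_i)=g_i$. Then $\sum_i\hat g(x_i)\ge s(\bar g-2\xi)$.

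Averaging with the weights in (F2) gives an edge $e$ of $F(\bx)$ on which $\hat g$ has mean at least $\bar g-2\xi$. Apply Lemma~\ref{lem:states} to $F(\bx,\by)\cup F(\by,\bz)$, the state $\pi$ and the edge $e$. Let $Q'$ be the set of vertices of $Q$ that are not near. Averaging over the $t$ resulting states gives a state $\tau$ on $e$, the end of a route from $\pi$, with
\[
\sum_{a\in Q'}\hat g\bigl(\tau(\chi(a))\bigr)\ge(\bar g-2\xi)|Q'|.
\]
Send $Q$ along this route. No neighbour of a vertex of $Q$ is settled, so the tests of the new frame at vertices of $Q$ are safe. Also $|Q|\le\lambda n\le\eta_2^*n/2$. Apply Lemma~\ref{lem:settle}, keeping the tests of $\bz$ safe. Each $a\in Q'$ is settled at a vertex whose $g$-value is at least $\hat g(\tau(\chi(a)))$. Each near vertex contributes at most one to the required sum. The claim follows.
\end{proof}

It remains to keep the hypothesis on $\nu_W$ valid while the pieces are embedded. We do this by discarding a few host vertices.

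\begin{claim}\label{clm:all}
Starting from the partial embedding of Claim~\ref{clm:absorber}, all remaining pieces can be processed so that \textup{(I)} holds.
\end{claim}
\begin{proof}
Put $p=\lceil\log_2(32/\mu)\rceil$ and $q=1+p(2s-1)$. Then $2^p\ge8q$ and $\nu^p\ge\mu^{O(1)}$. Define
\[
\Phi(W)=\frac1{|W|}\sum_{v\in W}\nu_W(v)^p.
\]
This is the mean over $W^q$ of a function with values in $\{0,1\}$ that does not depend on $W$. Its first coordinate is $v$, and the others form $p$ independent trials. For $u\in W$, let $g(u)$ be the average, over the $q$ coordinates, of the conditional mean of this function given that the coordinate equals $u$. Then $g$ takes values in $[0,1]$, has mean $\Phi(W)$, and satisfies $qg(v)\ge\nu_W(v)^p$.

Let $\varnothing\ne Z\subsetneq W$, and put $\varepsilon=|Z|/|W\setminus Z|$. If $P_U$ denotes the uniform measure on $U$, then $P_{W\setminus Z}=P_W+\varepsilon(P_W-P_Z)$. Expand the $q$-fold product. When $2q\varepsilon\le1$, the terms of degree at least two in $\varepsilon$ contribute at most $(1+2\varepsilon)^q-1-2q\varepsilon\le4q^2\varepsilon^2$. Hence
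\begin{equation}\label{eq:taylor}
\Phi(W\setminus Z)\le\Phi(W)+\frac q{|W\setminus Z|}\sum_{u\in Z}\bigl(\Phi(W)-g(u)\bigr)+\frac{4q^2|Z|^2}{|W\setminus Z|^2}.
\end{equation}

Start with the set $W$ of unused vertices outside $R$. It has size at least $(1-2\alpha)n$. Lemma~\ref{lem:central}(1) therefore gives $\nu_W(v)\le(4.1/s)(1-2\alpha)^{-2s}\le\nu$ for all $v\in W$, and so $\Phi(W)\le\nu^p$. While an unprocessed piece remains, perform one of the following steps.
\begin{enumerate}
\item If some $v\in W$ has $\nu_W(v)>2\nu$, discard it from $W$.
\item Otherwise process a piece by Claim~\ref{clm:piece}, with the function $g$ defined above, and remove the newly used vertices from $W$.
\end{enumerate}
We show by induction that $\Phi(W)\le2\nu^p$ and that at most $\mu n/8$ vertices are discarded. Assume this before some step. At most $n-m$ vertices are ever used, by~\eqref{eq:order}. So before and after the step,
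\[
|W|\ge m-|R|-\mu n/8-1\ge\mu n/2.
\]
Thus Claim~\ref{clm:piece} is applicable in a step of the second kind. Each step removes at most $\lambda n$ vertices, so~\eqref{eq:taylor} applies.

In a step of the first kind, $qg(v)\ge(2\nu)^p$ and $q\Phi(W)\le2q\nu^p\le(2\nu)^p/4$. Also $\mu n/2\ge16q^2/(2\nu)^p$. Hence~\eqref{eq:taylor} shows that $\Phi$ decreases by at least $(2\nu)^p/(2n)$.

In a step of the second kind, $\Phi$ increases by at most
\[
\frac{2q}{\mu n}\bigl(2\xi|Z|+n_Q\bigr)+\frac{16q^2\lambda|Z|}{\mu^2n}.
\]
The sets $Z$ of different steps are disjoint, and $\sum_Qn_Q\le\lambda n$ by~\eqref{eq:near}. All these increases together are therefore at most
\[
\frac{4q\xi}\mu+\frac{2q\lambda}\mu+\frac{16q^2\lambda}{\mu^2}\le\nu^p.
\]
If $N$ vertices have been discarded up to and including the current step, we conclude that
\[
0\le\Phi(W)\le2\nu^p-\frac{N(2\nu)^p}{2n}.
\]
This gives $\Phi(W)\le2\nu^p$ and $N\le4\cdot2^{-p}n\le\mu n/8$, which completes the induction. Each step discards a vertex or processes a piece, so all pieces are eventually processed.
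\end{proof}

\subsection{Exact completion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Claims~\ref{clm:absorber} and~\ref{clm:all}. By (I), every waiting vertex is near and waits in $\bz$, all tests of $\bz$ are safe, and $R$ is unused. By~\eqref{eq:near}, Lemma~\ref{lem:settle} applies to $\bz$ with $\Lambda=\varnothing$ and $\mathcal T=\varnothing$. It settles all remaining vertices, so $\psi$ becomes an embedding of $J$.

By~\eqref{eq:order}, exactly $m$ host vertices are unused. Each is accepted by at least $m$ chains. We can therefore assign them greedily to distinct chains that accept them. Call these $m$ chains active.

Keep $\psi$ on the vertices of $H$ that are not centres, and place the centres as follows.
\begin{enumerate}
\item In an inactive chain, place $a_i$ at $\psi(b_i)$ for every $i$.
\item In an active chain, place $a_r$ at the assigned host vertex, and place $a_i$ at $\psi(b_{i+1})$ for $i<r$.
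\item The new vertices not yet accounted for are the helpers and the vertices $b_0$ of the $m$ active chains. By Lemma~\ref{lem:montgomery}, the tokens have a perfect matching to these vertices along attachments. Place each token at the image of its partner.
\end{enumerate}
The resulting map is a bijection from $V(H)$ to $V$. An edge of $H$ without a centre is an edge of $J$. Every other edge has exactly one centre. That centre takes either the position of a new vertex attached to it or a host vertex accepted by its chain. In each case the edge is mapped to an edge of $G$.
\end{proof}

\section{Degree and spectral conditions}\label{sec:applications}

A $(t,2^{-\Delta^C})$-thin $k$-graph with $\Delta\ge2$ has at least $2^{2^C}$ vertices. By increasing $C$, we may therefore assume below that $n$ is large. It then suffices to find a framework of some fixed order $s\ge200$.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
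We follow the reduction in~\cite{LSband}. Put $\delta=\hf_d(k,t)$, take $s$ large, and let $\mathcal S$ consist of the $s$-sets $S$ with $\delta_d(G[S])\ge(\delta+\varepsilon/2)\binom{s-d}{k-d}$. The definition of $\delta$ supplies subgraphs $F(S)$ satisfying (F1)--(F4).

To verify (F5), fix one vertex and sample $s-1$ others independently. All $s$ vertices are distinct with probability $1-O(s^2/n)$. Condition on distinct vertices in any $d$ given positions. Their relative degree in the sample has mean at least $\delta+\varepsilon-O(1/s)-o(1)$, and it changes by $O(1/s)$ when another sampled vertex is replaced. The implicit constants here depend only on $k$. Azuma's inequality and a union bound over the positions show that the sample lies outside $\mathcal S$ with probability at most $s^de^{-\Omega(\varepsilon^2s)}+o(1)<s^{-2}$. Theorem~\ref{thm:main} now applies.
\end{proof}

For the spectral condition we use two results of Liu~\cite[Lemma~2.4 and Theorem~4.8]{Liu}. In each link, choose a component of largest spectral radius. Call a triple \emph{principal} if it consists of a vertex and an edge of the chosen component of its link.

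\begin{lemma}[Liu]\label{lem:liu}
Let $0<\varepsilon<1/3$ and $\zeta>0$, and let $s$ be sufficiently large.
\begin{enumerate}
\item If $n$ is sufficiently large and $\sigma(G)\ge(2/3+\varepsilon)n$, then every six-set lies in at least $(1-s^{-2})\binom{n-6}{s-6}$ sets $S$ of size $s$ with $\sigma(G[S])\ge(2/3+\varepsilon/2)s$.
\item Let $G'$ be an $s$-vertex $3$-graph with $\sigma(G')\ge2s/3$. Either its principal triples lie in one spanning tight component satisfying \textup{(F2)} and \textup{(F3)}, or there is a partition $V(G')=A\mathbin{\dot\cup}B$ of one of the following kinds:
\begin{itemize}
\item $|A|=(1/3\pm\zeta)s$, and at most $\zeta s^3$ edges lie in $B$;
\item $|A|=(1/3\pm\zeta)s$ or $|A|=(2/3\pm\zeta)s$, and at most $\zeta s^3$ edges have exactly one vertex in $A$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
We may assume that $\varepsilon<1/3$. Choose $\zeta$ small in terms of $\varepsilon$, and then choose $s$ large. Let $\mathcal S$ consist of the $s$-sets $S$ with $\sigma(G[S])\ge(2/3+\varepsilon/2)s$. Averaging Lemma~\ref{lem:liu}(1) over the six-sets through a vertex gives (F5).

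Let $S\in\mathcal S$, and suppose that $G[S]$ has a partition as in Lemma~\ref{lem:liu}(2). Since $|B|\ge s/4$, some $v\in B$ lies in at most $12\zeta s^2$ of the edges counted there. Deleting them changes the spectral radius of its link by at most $\sqrt{24\zeta}\,s$, by the Frobenius norm bound. In the first case, the remaining link has no edge inside $B$. In the second, it has no edge between $A$ and $B$. In both cases its spectral radius is at most $(2/3+O(\zeta))s$. This contradicts $S\in\mathcal S$. Hence the principal triples of $G[S]$ lie in a tight component $F(S)$ satisfying (F1)--(F3).

We check (F4) as in~\cite{Liu}. Let $S,S'\in\mathcal S$ with $|S\cap S'|=s-1$, and fix $v\in S\cap S'$. The chosen components of the links of $v$ in $G[S]$ and $G[S']$ each have more than $s/2$ vertices, and both lie in the $s$-set $(S\cup S')\setminus\{v\}$. They therefore share a vertex $u$. Both $F(S)$ and $F(S')$ have an edge containing $\{u,v\}$, so their union is tightly connected. Theorem~\ref{thm:main} completes the proof.
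\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polylog}]
Every guest in the statement has maximum degree at most $\Delta=\lceil2t(\log n)^c\rceil^{k-1}$. For small $c$ and large $n$, we have $2^{-\Delta^C}\ge n^{-1/4}$. It thus suffices to show that the guests are $(t,n^{-1/4})$-thin. The blow-ups satisfy alternative~(b). The shadow of a triangulation of the sphere is planar. By the theorem of Lipton and Tarjan~\cite{LiptonTarjan}, deleting $O(\sqrt{n/\beta})$ vertices from a planar graph leaves components of order at most $\beta n$. Taking $\beta=n^{-1/4}$ gives alternative~(a).
\end{proof}

\begin{remark}\label{rem:final}
Theorem~\ref{thm:main} applies to any host in which a framework is known. For example, the proof of~\cite[Theorem~4.10]{Liu} constructs one when $\sigma(G)$ is slightly below $2n/3$ and $G$ is far from the three barriers in Lemma~\ref{lem:liu}. Such a host therefore contains all the guests in Theorem~\ref{thm:spectral}. We have not determined the best exponent $C$. Nor do we settle the conjecture of~\cite{LSband} that $\hf_d(k,t)$ always equals the threshold for the corresponding power of a Hamilton cycle. Whenever that equality holds, the degree condition in Theorem~\ref{thm:degree} is asymptotically best possible.
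\end{remark}

\end{document}
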